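\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\MS}{\mathrm{MS}}
\newcommand{\Diff}{\mathrm{Diff}^1}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\def\qed{{\hfill{\vrule height5pt width3pt depth0pt}\medskip}}

\begin{document}
\begin{center}
{\LARGE Proof of the Newhouse--Palis conjecture on the first bifurcation of
Morse--Smale diffeomorphisms in the $C^1$ topology}
\vskip 0.5cm
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that at the first bifurcation of a generic $C^1$ arc of diffeomorphisms
starting at a Morse--Smale system the nonwandering set consists of finitely many
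orbits. The bifurcation is caused by one non-hyperbolic periodic orbit or by one
orbit of tangency. The result holds on every closed manifold. The main tool is a
closing lemma for arcs which creates no recurrence before the chosen orbit is
closed.
\end{abstract}

\section{Introduction}

The aim of this paper is to determine how a generic one-parameter family of
diffeomorphisms leaves the set of Morse--Smale systems. Two ways are classical: a
periodic orbit loses its hyperbolicity, or the invariant manifolds of two periodic
orbits become non-transversal. Newhouse and Palis \cite{NP2} conjectured in 1976
that generically there is no third way. The question is basic for bifurcation
theory, because it asks whether the loss of stability of the simplest systems is
always visible on periodic orbits; see \cite{PT,HMS} for the background.

The closest earlier work is that of Newhouse, Palis and Takens
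\cite{NP1,NP2,NPT}. They describe the first bifurcation of a generic arc
\emph{under the assumption} that the limit set at this parameter consists of
finitely many orbits. What has to be excluded is the sudden appearance of an
aperiodic recurrent set in a Kupka--Smale diffeomorphism. The account in \cite{HMS}
records essentially no further progress, and we know of no proof in any class $C^r$,
even for surfaces. Sander and Yorke \cite{SY} proved a related statement for maps of
the interval. For arcs which start at a hyperbolic diffeomorphism with an infinite
nonwandering set the picture is different: Horita, Muniz and Sabini \cite{HMS} found
many Kupka--Smale diffeomorphisms on the boundary of hyperbolicity.

We remove the finiteness assumption for $C^1$ arcs, in all dimensions. For a generic
$C^1$ arc starting at a Morse--Smale diffeomorphism, the first diffeomorphism which
is not Morse--Smale has finitely many periodic orbits and exactly one degenerate
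orbit, periodic or heteroclinic, and there are no other nonwandering orbits
(Theorem~\ref{thm:main} in Section~\ref{sec:main}). The conjecture for $C^r$ arcs
with $r\geq2$ is not settled here.

The known closing and connecting lemmas \cite{Pu,PR,H,BC} do not suffice for this.
They produce a periodic orbit, but on the way the perturbed arc may first acquire
another aperiodic set. Our method is to close the \emph{shortest} pseudo-orbit,
where the length is the sum of the jumps, at the first parameter at which a short
one exists. We show that any other recurrence of the perturbed arc would give a
still shorter pseudo-orbit. The perturbation must also be small in the direction of
the parameter, and for this we extend the algebraic lemma of Pugh.

Several ingredients have known sources. Spreading a perturbation along a piece of
orbit is due to Pugh \cite{Pu,PR}, and our induction on the dimension follows Mai
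\cite{Ma} and Wen \cite{W}. The use of a hyperbolic distance to keep the selected
points inside a box is taken from the proof of the closing lemma presented in
\cite{Cr}. Shortcuts of pseudo-orbits go back to Hayashi \cite{H} and to Bonatti and
Crovisier \cite{BC}.

The paper is organized as follows. Section~\ref{sec:notation} fixes the notation.
In Section~\ref{sec:gates} we introduce gates, that is, points through which all the
new recurrence of an arc has to pass. In Section~\ref{sec:closing} we show how to
create a gate. Section~\ref{sec:toy} contains a toy example, and in
Section~\ref{sec:main} we prove the main theorem.

\section{Arcs of diffeomorphisms and chain recurrence}
\label{sec:notation}

\subsection{Basic notation}

Let $M$ be a closed smooth manifold of dimension $d\geq2$. By $\MS$ we denote the
open set of Morse--Smale diffeomorphisms in $\Diff(M)$, and by $\Omega(f)$ the
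nonwandering set of $f$.

\begin{definition}
An \emph{arc} is a family $\xi=(f_t)_{t\in[0,1]}$ of diffeomorphisms of $M$ such
that $(t,x)\mapsto f_t(x)$ is of class $C^1$. Arcs carry the $C^1$ topology of maps
$[0,1]\times M\to M$. If $f_0\in\MS$, then the \emph{first bifurcation} $T(\xi)$ is
the least $t$ with $f_t\notin\MS$. We put $T(\xi)=2$ if there is no such $t$.
\end{definition}

\begin{definition}
A \emph{tangency orbit} is an orbit of non-transversal intersection of $W^u(q)$ and
$W^s(p)$, where $p,q$ are hyperbolic periodic orbits, possibly equal. An orbit is
\emph{degenerate} if it is a tangency orbit or a non-hyperbolic periodic orbit.
\end{definition}

\subsection{Chains and loops}

We write $b\dashv_f a$ if for every $\gamma>0$ there is a $\gamma$-pseudo-orbit of
$f$ from $b$ to $a$ with at least one step \cite{Co}. This relation is transitive,
and it is closed in $(f,b,a)$. A \emph{loop} is a Hausdorff limit of closed
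$\gamma$-pseudo-orbits with $\gamma\to0$, or equivalently a compact invariant set
which is internally chain transitive. Chain recurrence classes and $\alpha$- and
$\omega$-limit sets are loops. If $f_n\to f$, then every Hausdorff limit of loops of
$f_n$ is a loop of $f$.

Let $\cO$ be the set of diffeomorphisms all of whose loops are hyperbolic periodic
orbits. Since such orbits are robustly locally maximal, $\cO$ is open, each
$f\in\cO$ has finitely many of them, and they are continued along paths in $\cO$. We
have $\MS\subset\cO$.

\subsection{Results which we quote}

Besides the $\lambda$-lemma and the invariant manifold theorems \cite{PT,HPS} we use
three results.

\begin{description}
\item[Q1.] (Pugh \cite{Pu,PR}; see \cite{Cr} for the local form.) Let
$x\in\Omega(f)$ be non-periodic and let $\mathcal V$ be a $C^1$ neighborhood of $f$.
There is $N$ such that for every neighborhood $W$ of $\{x,\dots,f^N(x)\}$ some
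$g\in\mathcal V$, equal to $f$ outside $W$, has a periodic point in $W$.
\item[Q2.] (Bonatti and Crovisier \cite{BC}.) If all periodic orbits of $f$ are
hyperbolic and $x\dashv_f x$, then $x$ is periodic for some $g$ arbitrarily $C^1$
close to $f$.
\item[Q3.] (Brunovsk\'y \cite{Br}, Sotomayor \cite{So}; see also \cite{NP1,NPT}.)
In a generic $C^\infty$ arc each $f_t$ has at most one degenerate orbit.
\end{description}

\begin{lemma}\label{lem:one}
In a generic $C^1$ arc each $f_t$ has at most one degenerate orbit.
\end{lemma}
\textbf{Proof:} Such arcs are dense by Q3. Compact parts of invariant manifolds vary
continuously, so the pairs $(f,x)$ with $x$ on a degenerate orbit form an $F_\sigma$
set. Two degenerate orbits are distinct iff they contain points $x,x'$, in a suitable
order, with $\inf_j\dist(x,f^j(x'))>0$. This is also an $F_\sigma$ condition. Since
$[0,1]\times M^2$ is compact, the exceptional arcs form an $F_\sigma$ set. \qed

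\section{The birth of recurrence as a question about gates}
\label{sec:gates}

\begin{definition}
The arc $\xi=(f_t)$ has a \emph{gate} at $(s,z)\in(0,1)\times M$ if
\begin{description}
\item[G1.] $f_t\in\cO$ for $t<s$;
\item[G2.] $z$ is chain recurrent for $f_s$, and every loop of $f_s$ which does not
contain $z$ is a hyperbolic periodic orbit;
\item[G3.] there is a $C^1$ function $H$ near $z$, called the \emph{height}, with
$dH(z)\neq0$, such that for all $(t,b,a)\neq(s,z,z)$ close to $(s,z,z)$ with
$t\leq s$
\[
 b\dashv_{f_t}a\quad\Longrightarrow\quad H(a)<H(b).
\]
\end{description}
\end{definition}

For a given gate we fix $\delta>0$ and a small open ball $B\ni z$ such that G3 holds
on $[s-\delta,s]\times\bar B\times\bar B$. We use a $C^1$ chart $x=(x',x_d)$ around
$\bar B$ with $z=0$ and $H=x_d$. For $t\in[s-\delta,s]$ the set $\bar B$ contains no
chain recurrent point of $f_t$, except for $z$ when $t=s$. The chain recurrence class
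of $z$ is denoted by $K$.

A pair $(b,a)\in\bar B\times\bar B$ is a \emph{return} of a diffeomorphism $g$ if
$b\dashv_g a$ holds with pseudo-orbits whose intermediate points avoid $B$. A return
of an arc is a triple $(t,b,a)$, where $(b,a)$ is a return at time $t$. Limits of
returns are returns. If $\varphi$ is a diffeomorphism with compact support in $B$,
then the returns of $\varphi\circ g$ are the pairs $(b,\varphi(a))$, where $(b,a)$ is
a return of $g$. By G1, G2 and compactness we also have:
\begin{equation}\label{eq:outside}
\parbox{0.85\textwidth}{for arcs close to $\xi$ and $t\leq s$, every loop which
avoids $B$ is a hyperbolic periodic orbit, the continuation of a periodic orbit of
$\xi$.}
\end{equation}

\begin{lemma}\label{lem:descent}
Let $H$ be continuous on a compact metric space $X$. Let $\Sigma\subset X^2$ and
$Z',Z''\subset X$ be closed, with $H$ constant on $Z'\cup Z''$. Assume that
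\begin{equation}\label{eq:descent}
H(a)<H(b)\quad\text{or}\quad(b,a)\in Z'\times Z''
\end{equation}
for all $(b,a)\in\Sigma$. Then \eqref{eq:descent} holds also for every limit $(b,a)$
of the end points of sequences $x_0,\dots,x_r$, with any $r\geq1$, for which
$\max_k\dist((x_k,x_{k+1}),\Sigma)\to0$.
\end{lemma}
\textbf{Proof:} Let $H=0$ on $Z'\cup Z''$ and fix $\gamma>0$. Eventually each step
either decreases $H$ or has both ends in $\{|H|<\gamma\}$. Hence
$H(x_l)\leq H(x_k)+2\gamma$ for $k\leq l$. If $b\notin Z'$, then the first step
decreases $H$ by an amount independent of $\gamma$. If $a\notin Z''$, then so does
the last one. \qed

A pseudo-orbit from $\bar B$ to $\bar B$ is cut by its visits to $B$ into approximate
returns. Therefore Lemma~\ref{lem:descent} and \eqref{eq:outside} give the following
criterion.

\begin{lemma}\label{lem:criterion}
Let $\xi$ have a gate and let $\xi'=(f_t')$ be close to $\xi$. Let
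$s'\in(s-\delta,s]$ and let $H'$ be a $C^1$ function on $\bar B$ without critical
points. If $H'(a)<H'(b)$ for all returns of $\xi'$ with $t\in[s-\delta,s']$, then
$f'_t\in\cO$ for $t\leq s'$. If the inequality fails for exactly one return, and this
return has the form $(s',z',z')$ with $z'\in B$, then $\xi'$ has a gate at $(s',z')$,
and $z'$ is the only chain recurrent point of $f'_{s'}$ in $\bar B$.
\end{lemma}

We now describe two ways of modifying a gate.

\begin{lemma}\label{lem:down}
Let $\xi$ have a gate. Let $(\varphi_t)$ be an arc close to the identity, supported
in $B$, with $H\circ\varphi_t\leq H$. If $H(\varphi_s(z))<H(z)$, then
$\varphi_t\circ f_t\in\cO$ for all $t\leq s$. If $\varphi_s(z)=z$, then
$(\varphi_t\circ f_t)$ has a gate at $(s,z)$ with the same height and the same class
$K$.
\end{lemma}
\textbf{Proof:} Apply Lemma~\ref{lem:criterion}. In the second case, for either map,
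the pseudo-orbits from $z$ to $z$ visit $\bar B$ only close to $z$. So they are
pseudo-orbits of the other map as well, and the classes agree. \qed

\begin{lemma}\label{lem:move}
Let $\xi$ have a gate, let $\xi_n=(f_{n,t})\to\xi$, and let $\alpha_n(t,x)$ and
$\beta_n(x)$ tend to $0$ in $C^1$. Assume that the function
\[
 G_n(t,b,a)=H(a)-H(b)+\alpha_n(t,a)+\beta_n(b)
\]
has a nonnegative maximum over the returns of $\xi_n$ with $t\in[s-\delta,s]$,
attained at $(t_n,b_n,a_n)$. Then $(t_n,b_n,a_n)\to(s,z,z)$. For large $n$ there are
arcs $(\varphi_{n,t})$, supported in $B$ and tending to the identity, such that
$\varphi_{n,t_n}(a_n)=b_n$ and $(\varphi_{n,t}\circ f_{n,t})$ has a gate at
$(t_n,b_n)$. The class of $b_n$ meets $\bar B$ only in $b_n$.
\end{lemma}
\textbf{Proof:} By G3, any sequence of returns of $\xi_n$ with $t\in[s-\delta,s]$ and
$\liminf G_n\geq0$ tends to $(s,z,z)$. In particular the maxima $m_n$ tend to $0$.
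Subtracting small quadratic terms from $\alpha_n$ and $\beta_n$ we make the
maximizer unique. Put $H_n=H-\beta_n$. On a fixed smaller ball around $z$ define
$\varphi_{n,t}$ by
\[
 \varphi_{n,t}(x)'=x'+b_n'-a_n',\qquad
 H_n(\varphi_{n,t}(x))=H(x)+\alpha_n(t,x)-m_n,
\]
and extend it to $B$ by a fixed cut-off. These arcs tend to the identity and
$\varphi_{n,t_n}(a_n)=b_n$. For a return $(t,b,a)$ of $\xi_n$ with $a$ in the smaller
ball we have
\[
 H_n(\varphi_{n,t}(a))-H_n(b)=G_n(t,b,a)-m_n,
\]
which is negative except at the maximizer. For the other returns the left side is
negative when $n$ is large, since there $G_n$ stays below a negative constant. Apply
Lemma~\ref{lem:criterion}. \qed

\section{How to close an orbit without creating other recurrence?}
\label{sec:closing}

\begin{theorem}\label{thm:closing}
Let $(f_t)$ be an arc and $T\in(0,1)$. Assume that $f_t\in\cO$ for $t<T$ and that
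$f_T$ has a nonwandering point $x$ which is not periodic. Then there is a smooth
isotopy $\Theta_t$ such that the arc $(\Theta_t^{-1}\circ f_t\circ\Theta_t)$ is a
limit of arcs which have a gate.
\end{theorem}

The proof needs two lemmas.

\subsection{The algebraic lemma with a parameter}

For $X_k=0$ the next lemma is a form of the algebraic lemma of Pugh. The vectors
$Y_k$ will measure the drift of an orbit with the parameter.

\begin{lemma}\label{lem:alg}
Let $A_k\colon E\to E_k$, $k\geq0$, be isomorphisms of a finite dimensional space $E$
onto Euclidean spaces $(E_k,|\cdot|)$. Let $X_k\in E_k$ be bounded and put
$Y_k=\sum_{i=1}^kA_i^{-1}X_i$. Assume that
\begin{equation}\label{eq:Y}
 \zeta(Y_k)\to0\quad\text{for every }\zeta\in E^*\text{ with }
 \textstyle\sum_k|\zeta\circ A_k^{-1}|<\infty.
\end{equation}
Then for all $\eta,\kappa>0$ there are a Euclidean norm $\|\cdot\|$ on $E$ and an
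integer $N$ such that each $v\in E$ is a sum $u_0+\dots+u_{N-1}$ with
\begin{gather}
 \|v_k-v/2\|\leq(1/2+\kappa)\|v\|,\quad\text{where }v_k=u_0+\dots+u_{k-1},
 \label{eq:ball}\\
 |A_ku_k|\,\bigl(\|A_k^{-1}\|+\|Y_k\|\bigr)\leq\eta\|v\|.\label{eq:small}
\end{gather}
\end{lemma}
\textbf{Proof:} We use induction on $\dim E$, the case $E=0$ being trivial. In an
auxiliary norm on $E$ put $c_k=|A_k^{-1}|$ and $w_k=c_k/(c_k+|Y_k|)$. If
$\sum c_k=\infty$, we use $|Y_k|\leq C\sum_{i\leq k}c_i$. If $\sum c_k<\infty$, then
$Y_k\to0$ by \eqref{eq:Y}, so $|Y_k|\leq C\sum_{i>k}c_i$. In both cases
$\sum w_k=\infty$ by the Abel--Dini theorem. Choose unit vectors $e_k$ with
$|A_ke_k|=1/c_k$. By compactness there is a unit vector $e$ such that for each
neighborhood of $e$ the sum of $w_k$ over those $k$ for which $e_k$ lies in this
neighborhood diverges.

The induced maps $\bar A_k\colon E/\mathbb Re\to E_k/\mathbb RA_ke$ satisfy the
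assumptions. Applying the lemma to them with $\eta/2$ and $\kappa/3$ we get a norm,
an integer $\bar N$ and decompositions $\bar v=\sum\bar u_k$. For $k<\bar N$ lift
$\bar u_k$ to $u_k$ with $A_ku_k\perp A_ke$. Then $|A_ku_k|=|\bar A_k\bar u_k|$ and
$|u_k|\leq C\|\bar v\|$. Take a linear form $\lambda$ with $\lambda(e)=1$ and define
\[
 \|y\|^2=\|\bar y\|^2+\varepsilon^2\lambda(y)^2.
\]
As $\varepsilon\to0$, we have $\|A_k^{-1}\|\to\|\bar A_k^{-1}\|$ and
$\|Y_k\|\to\|\bar Y_k\|$. So for small $\varepsilon$ the estimate \eqref{eq:small}
holds for $k<\bar N$. Moreover, for $k\leq\bar N$,
\[
 \|v_k-v/2\|\leq
 \sqrt{(1/2+\kappa/3)^2\|\bar v\|^2+\varepsilon^2\lambda(v)^2/4}
 +\varepsilon|\lambda(v_k)|\leq(1/2+2\kappa/3)\|v\|.
\]
Fix such an $\varepsilon$. The remainder is $v-v_{\bar N}=ce$ with $|c|\leq C\|v\|$.

Choose a finite set $I$ of indices $k>\bar N$ with $|e_k-e|<\gamma$, for which
$W=\sum_{k\in I}w_k$ is large. Put $u_k=cw_ke_k/W$ for $k\in I$, put
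$u_{\bar N}=ce-\sum_{k\in I}u_k$, and let the remaining $u_k$ be zero. The left side
of \eqref{eq:small} is at most $C\|v\|/W$ for $k\in I$, and at most $C\gamma\|v\|$
for $k=\bar N$. The new partial sums lie within $C\gamma\|v\|$ of the segment
$[v_{\bar N},v]$. Here $C$ does not depend on $\gamma$ and $W$, so it is enough to
take $\gamma$ small and $W$ large. \qed

\subsection{The elementary push}

Let $n$ be a unit vector of a Euclidean space and let $Q=\{\|y\|\leq1+\kappa\}$. We
call a pair $(y,y')$ \emph{short} if $\|y-y'\|\leq\frac1{100}$, and \emph{long} if
$\|y+n\|\leq\frac1{100}$ and $\|y'-n\|\leq\frac1{100}$.

\begin{lemma}\label{lem:push}
There are $\kappa\in(0,10^{-4})$, $c>0$ and a $C^1$ function $\psi$ with values in
$[0,1]$, vanishing outside $Q$, with $\psi(-n)=1$, such that the following holds for
all $\tau\in[0,1]$, $y\in Q$ and $y'=y+2\tau\psi(y)n$.
\begin{description}
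\item[1.] $1+\tau\,d\psi(y)w\geq c$ whenever $\|w-n\|\leq1+\kappa/2$.
\item[2.] If $\|y\|,\|y'\|\geq1-2\kappa$, then $(y,y')$ is short or long.
\item[3.] If $(y,y')$ is long, then $\|y\|+\|y'\|\leq2$, with equality only for
$y=-n$ and $\tau=1$.
\end{description}
\end{lemma}
\textbf{Proof:} Let $j(y)$ be the least $\lambda\geq0$ with $y+n\in\lambda(Q+n)$. It
is a sublinear function of $y+n$, smooth for $y\neq-n$, and $j(y)\geq\|y+n\|/3$. For
$w$ as in the first assertion we have $dj(y)w\leq j(w-n)\leq1-c'$, with $c'>0$
depending on $\kappa$.

Round off the corners of $\max(1-\lambda,0)$ to get a $C^1$ function $\theta$ on
$[0,\infty)$ with $\theta(0)=1$, $\theta'(0)=0$, $\theta=0$ on $[1,\infty)$, and
\[
 -1-c'\leq\theta'\leq0,\qquad
 \theta(\lambda)\leq2(1-\lambda)\ \text{on }[0,1],\qquad
 \theta(\lambda)\leq1-18\lambda^2\ \text{on }[0,\tfrac1{100}].
\]
Put $\psi=\theta\circ j$. The first assertion holds with $c=c'^2$.

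If the second one failed for a sequence $\kappa\to0$, we would get limit points
$y,y'$ on the unit sphere. If $y\neq-n$, then $j\to1$ along the sequence, so
$\psi\to0$ and $y'=y$. If $y=-n$, then $y'=\pm n$. Both cases are contradictory.

Finally, for a long pair write $y=-n+p$ and $y'=n+p-\sigma n$, where
$\sigma=2(1-\tau\psi(y))\leq\frac2{100}$. Since $\psi(y)\leq1-2\|p\|^2$, we have
$\sigma\geq4\|p\|^2$. Therefore
\[
 \|y\|^2+\|y'\|^2=2-2\sigma+\sigma^2-2\sigma\langle p,n\rangle+2\|p\|^2
 \leq2-\sigma/2,
\]
and $\sigma=0$ only if $p=0$ and $\tau=1$. \qed

By the first assertion the maps $y\mapsto y+\tau\psi(y)w$ are diffeomorphisms
supported in $Q$, and their inverses have uniformly bounded derivatives. From now on
$\kappa$ is fixed.

\subsection{Proof of Theorem~\ref{thm:closing}}

\textbf{The box.} Put $E=T_xM$ and $A_k=Df_T^k(x)$. The derivative of $f_t^k(x)$ in
$t$ at $t=T$ equals $A_kY_k$, where $Y_k$ is as in Lemma~\ref{lem:alg} and
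$X_k=\partial_tf_t(f_T^{k-1}(x))|_{t=T}$. For the covectors $\zeta$ appearing in
\eqref{eq:Y} the sequence $\zeta(Y_k)$ converges, and its limit is $\zeta(Y)$ for
one vector $Y\in E$. Let $V$ be a smooth vector field with $V(x)=-Y$, and let
$\Theta_t$ be its flow for time $t-T$. The conjugation by $\Theta_t$ replaces $Y_k$
by $Y_k-Y-A_k^{-1}V(f_T^k(x))$. So we may assume \eqref{eq:Y}.

Fix $\eta>0$ and apply Lemma~\ref{lem:alg} with $\eta$ and $\kappa/4$. Identify a
neighborhood of $x$ with a neighborhood of $0$ in $E$. Let $U$ be a small open ball
around $0$ in the norm $\|\cdot\|$, and let $\delta>0$ be small. Then the sets
$f_t^k(\bar U)$, $0\leq k\leq N$, are disjoint for $|t-T|\leq\delta$. For $t<T$ the
chain recurrent points of $f_t$ are periodic, with bounded periods. Hence $\bar U$
contains none of them for $T-\delta\leq t<T$. Let $\rho$ be the hyperbolic
(Poincar\'e) distance in $U$.

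\medskip\noindent
\textbf{The shortest circuit.} A \emph{circuit} of $f_t$ is a cyclic sequence of
\emph{jumps} $(a_i,b_i)\in U^2$, $i=1,\dots,m$, $m\geq1$, with
$b_i\dashv_{f_t}a_{i+1}$. Its \emph{length} is $\sum\rho(a_i,b_i)$. Since $x$ is
nonwandering for $f_T$, there are arbitrarily short circuits with $t<T$.

Let $t$ vary in a compact part of $[T-\delta,T)$. There is $\gamma>0$ such that no
closed $\gamma$-pseudo-orbit meets $\bar U$. In a run of consecutive jumps which are
much smaller than $\gamma$ the points $a_i$ are thus $\gamma/2$-separated, so such
runs have bounded size. Hence circuits of length at most $1$ have a bounded number of
jumps, and we can pass to limits. A jump which tends to $\partial U$ becomes trivial,
and trivial jumps can be deleted by the transitivity of $\dashv$. Not all jumps
disappear, because $\bar U$ has no chain recurrent points.

Consequently, for small $\varepsilon>0$ there is a least $s\in[T-\delta,T)$ for which
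$f_s$ has a circuit of length at most $\varepsilon$, and $s>T-\delta/2$. Moreover,
$f_s$ has a shortest circuit $(a_i,b_i)_{i=1}^m$. We may assume that
$\ell_i=\rho(a_i,b_i)>0$ for all $i$. With $L=\sum\ell_i\leq\varepsilon$ we have:
\begin{equation}\label{eq:min}
\parbox{0.85\textwidth}{every circuit of $f_s$ has length $\geq L$, and for
$T-\delta\leq t<s$ every circuit of $f_t$ has length $>L$.}
\end{equation}

Around the midpoint $c_i$ of $a_i$ and $b_i$ we use normal coordinates $y\in E$,
scaled so that $\rho(c_i,y)=\ell_i\|y\|/2$. Then $a_i=-n_i$ and $b_i=n_i$ for a unit
vector $n_i$. Let $Q_i=\{\|y\|\leq1+\kappa\}$. As $\varepsilon\to0$, these charts
become $C^1$ close to homotheties, and on sets of $\rho$-diameter $O(\varepsilon)$
the distance $\rho$ is a multiple of the Euclidean one, up to a factor $1+o(1)$.

The balls $Q_i$ are disjoint. Indeed, for $i\neq j$ the part of the circuit from
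$b_i$ to $a_j$ can be closed by the jump $(a_j,b_i)$. This omits the jumps $i$ and
$j$, so $\rho(a_j,b_i)\geq\ell_i+\ell_j$. Likewise
$\rho(a_i,b_j)\geq\ell_i+\ell_j$. If $Q_i$ met $Q_j$, the parallelogram law would
give, up to a factor $1+o(1)$,
\[
 \rho(a_j,b_i)^2+\rho(a_i,b_j)^2\leq2\rho(c_i,c_j)^2+\tfrac12(\ell_i+\ell_j)^2
 \leq\tfrac12\bigl((1+\kappa)^2+1\bigr)(\ell_i+\ell_j)^2,
\]
which is impossible.

Let $\tau(t)\in[0,1]$ be smooth, equal to $1$ for $|t-T|\leq\delta/2$ and to $0$ for
$|t-T|\geq\delta$. Define $h_t(y)=y+2\tau(t)\psi(y)n_i$ on $Q_i$, with $\psi$ given
by Lemma~\ref{lem:push} for $n_i$, and $h_t=\mathrm{id}$ elsewhere. We will show that
the arc $F_t=f_t\circ h_t$ has a gate at $(s,z)$, where $z=a_1$.

\medskip\noindent
\textbf{Shortening.} In an \emph{approximate circuit} the relations
$b_i\dashv a_{i+1}$ are replaced by $\gamma$-pseudo-orbits of $f_t$. A pseudo-orbit
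of $F_t$ consists of pseudo-orbits of $f_t$ joined by the jumps $(y,h_t(y))$ at its
points $y\in\bigcup Q_i$. We call these jumps \emph{passes}. Let $(y_k,y_k')$ be the
consecutive passes in one ball $Q_i$. They cut the pseudo-orbit into \emph{pieces},
running from $y_k'$ to $y_{k+1}$. We make the following observation.

\begin{quote}
(a) Assume that the pieces before and after the $k$-th pass both have their ends at
distance at least $(1-\kappa/4)\ell_i$, and that this pass is not long. Then these
two pieces can be closed up by two jumps in $Q_i$ of total length less than
$\ell_i/2$.
\end{quote}

Indeed, for small $\varepsilon$ the ends $y,y^*$ of such a piece satisfy
$\|y-y^*\|\geq2-\kappa$. So $\|y\|,\|y^*\|\geq1-2\kappa$ and
$\|y+y^*\|\leq\frac1{10}$. By Lemma~\ref{lem:push} the $k$-th pass is short. Hence
$\|y_{k+1}-y'_{k-1}\|\leq\frac{21}{100}$, and we use the jumps $(y_k,y_k')$ and
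$(y_{k+1},y_{k-1}')$. From (a) we deduce:

\begin{quote}
(b) If an approximate circuit has jumps in $Q_i$, and all of them are passes, then
one or two of its pieces can be closed up by at most two jumps in $Q_i$ of total
length at most $\ell_i$.
\end{quote}

If $\rho(y_k',y_{k+1})\leq\ell_i$ for some $k$, we close this piece. Otherwise
$\|y_k'\|+\|y_{k+1}\|>2$ for all $k$. Summing over the cycle and using the third
assertion of Lemma~\ref{lem:push}, we see that some pass is not long, and (a)
applies.

The operation (b) can only delete jumps in the other balls. So we can perform it for
$i=2,\dots,m$ in turn, and then let $\gamma\to0$. By \eqref{eq:min} we obtain:

\begin{quote}
(c) Let $T-\delta\leq t\leq s$. Consider approximate circuits with $\gamma\to0$ whose
jumps are passes in $Q_2,\dots,Q_m$ and at most two arbitrary jumps in $Q_1$. If the
total length of the jumps in $Q_1$ tends to $\ell$, then $\ell\geq\ell_1$. If $t<s$,
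then $\ell>\ell_1$.
\end{quote}

\noindent
\textbf{Condition G1.} Let $T-\delta\leq t<s$. If a loop of $F_t$ met some $Q_i$,
then (b), applied to all the balls, would give in the limit a circuit of length at
most $L$. This contradicts \eqref{eq:min}. So every loop of $F_t$ avoids the balls
and is a loop of $f_t$. For $t\leq T-\delta$ we have $F_t=f_t$.

\medskip\noindent
\textbf{Condition G3.} Let $T-\delta/2\leq t\leq s$, so that $h_t=h$ does not depend
on $t$. The set $X$ of those $y\in Q_1$ at which the pass is long is a compact
neighborhood of $z$. On $X$ define
\[
 H(y)=\|h(y)\|-\|y\|,\qquad\Delta(y)=2-\|y\|-\|h(y)\|.
\]
Then $dH(z)=2\langle n_1,\cdot\rangle\neq0$, and $\Delta>0$ on $X\setminus\{z\}$. If
$y,y^*\in X$ and $\rho(h(y),y^*)\geq\ell_1$, then $\|h(y)\|+\|y^*\|\geq2$, and so
\begin{equation}\label{eq:height}
 H(y^*)-H(y)=-\Delta(y)-\Delta(y^*)-2\bigl(\|h(y)\|+\|y^*\|-2\bigr)\leq0.
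\end{equation}
Equality holds only for $y=y^*=z$, in which case $\rho(h(y),y^*)=\ell_1$.

Take $\gamma$-pseudo-orbits of $F_t$ between two points of $X$, with $\gamma\to0$,
and let $y_0,\dots,y_r$ be their successive points in $Q_1$. Closing one piece and
using (c) we get
\[
 \liminf_{\gamma\to0}\ \min_k\rho(h(y_k),y_{k+1})\geq\ell_1,
\]
with strict inequality if $t<s$. Then (a) and (c) show that for small $\gamma$ all
the intermediate points $y_k$ lie in $X$. Now \eqref{eq:height} and
Lemma~\ref{lem:descent} give G3, on the whole of $X$.

\medskip\noindent
\textbf{Condition G2.} By (c), a loop of $F_s$ which meets one of the balls meets
$Q_1$. A chain recurrent point $y\in Q_1$ is an intermediate point of pseudo-orbits
going twice around. As above it follows that $y\in X$, and hence $y=z$. The loops
which avoid the balls are loops of $f_s\in\cO$.

It remains to see that $z$ is chain recurrent for $F_s$. It is enough to know that
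fine pseudo-orbits of $f_s$ from $b_i$ to $a_{i+1}$ have no intermediate points in
the balls. Otherwise $b_i\dashv y\dashv a_{i+1}$ for some $y\in Q_j$. Cut the circuit
at $y$ and at its $j$-th jump, and close the two parts by the jumps $(y,b_j)$ and
$(a_j,y)$. Since $\|y-n_j\|+\|y+n_j\|<3$, the two circuits have total length
\[
 L-\ell_j+\rho(y,b_j)+\rho(a_j,y)<L+\ell_j\leq2L.
\]
One of them contradicts \eqref{eq:min}.

\medskip\noindent
\textbf{Spreading the perturbation.} The arc $(F_t)$ is not $C^1$ close to $(f_t)$,
but a conjugate arc is. For each $i$ decompose $v=2n_i$ by Lemma~\ref{lem:alg}. Put
$h_{t,k}(y)=y+\tau(t)\psi(y)v_k$ on $Q_i$ and $h_{t,k}=\mathrm{id}$ elsewhere. By
\eqref{eq:ball} and Lemma~\ref{lem:push} these are diffeomorphisms, with
$h_{t,0}=\mathrm{id}$ and $h_{t,N}=h_t$. Define
\begin{align*}
 \Phi_t&=f_t^k\circ h_{t,k+1}\circ h_{t,k}^{-1}\circ f_t^{-k}
   &&\text{on }f_t^k(U),\quad0\leq k<N,\\
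 \Psi_t&=f_t^k\circ h_{t,k}\circ h_t^{-1}\circ f_t^{-k}
   &&\text{on }f_t^k(U),\quad1\leq k\leq N.
\end{align*}
Both maps are the identity elsewhere, and for $|t-T|\geq\delta$. A direct computation
gives $f_t\circ\Phi_t=\Psi_t\circ F_t\circ\Psi_t^{-1}$. Since $\Psi_t$ is the
identity on $U$, the arc $(f_t\circ\Phi_t)$ has a gate at $(s,z)$.

In the chart of $Q_i$ we have
$h_{t,k+1}\circ h_{t,k}^{-1}(y)=y+\tau\psi(h_{t,k}^{-1}(y))u_k$. The derivative of
this map is $I+u_k\otimes\omega$, where the covector $\omega$ is bounded by a
constant $C$ which depends only on $\kappa$. Its derivative in $t$, measured in $M$,
tends to $0$ with $\varepsilon$. Hence on $f_t^k(Q_i)$
\[
 D\Phi_t-I=A_ku_k\otimes(\omega\circ A_k^{-1})+o(1),\qquad
 \partial_t\Phi_t=-\omega(Y_k)\,A_ku_k+o(1).
\]
The errors are as small as we wish if we choose first $U$ and $\delta$, and then
$\varepsilon$, small enough. By \eqref{eq:small} both main terms are bounded by
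$2C\eta$. Since $\eta$ is arbitrary, the proof is complete. \qed

\section{A toy example}
\label{sec:toy}

Two planar models show the two kinds of gates which appear in the next section. We
check only G3, with $s=0$.

For the saddle-node $f_t(x,y)=(x-x^2+t,\,y/2)$ take $z=0$ and $H=x+y^2$. Then
$H\circ f_t-H=t-x^2-\frac34y^2$, which is negative for $t\leq0$ except at the gate.
Here $z$ is periodic.

Now let $f_t(x,y)=(\lambda x,\mu y)$ near a saddle, with $0<\mu<1<\lambda$, and let
\[
 f_t(1+x,y)=(t-x^2+y,\,1-x)
\]
near $(1,0)$. Assume that the points with $x<0$ go to a sink. Take $z=(0,1)$ and
$H=x+\frac12(y-1)^2$. A point $b=(b_1,b_2)$ near $z$ returns only if $b_1\geq0$. It
leaves the saddle at a point $(1+x,y)$ with $0\leq y\leq Cb_1^\theta$, where
$\theta=-\log\mu/\log\lambda$. For the return $(t,b,a)$ we get
\[
 H(a)-H(b)=t-\tfrac12x^2-\tfrac12(b_2-1)^2+(y-b_1).
\]
If $\lambda\mu<1$, then $\theta>1$ and G3 holds at the homoclinic tangency $z$. If
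$\lambda\mu>1$, then G3 fails, and periodic orbits exist already at the parameters
$t=\lambda^{-n}-\mu^n<0$. In that case there is earlier recurrence, which avoids the
saddle. The next section exploits this alternative in general, without computing any
eigenvalues.

\section{Application to the first bifurcation}
\label{sec:main}

\begin{theorem}\label{thm:main}
Let $M$ be a closed manifold of dimension $d\geq2$. In the space of $C^1$ arcs
$\xi=(f_t)$ with $f_0\in\MS$ there is a residual set with the following property. If
$T=T(\xi)\leq1$, then $f_T$ has finitely many periodic orbits and exactly one
degenerate orbit $\Gamma$, and
\[
 \Omega(f_T)\subset\mathrm{Per}(f_T)\cup\Gamma.
\]
In particular $f_T$ is not Kupka--Smale, and its limit set consists of finitely many
orbits.
\end{theorem}

Let $\cG$ be the set of arcs with $f_0\in\MS$ for which $T=2$, or every nonwandering
orbit of $f_T$ is periodic or a tangency orbit. The main task is to show that $\cG$
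is residual. Suppose that it is not. Then there is a nonempty open set $\cU$ of arcs
such that $\cG$ is not residual in any nonempty open subset of $\cU$. In the
following subsections we
\begin{itemize}
\item show that $\cU$ contains arcs with gates, and that no such gate is periodic;
\item choose a gate whose class has the least number of periodic orbits;
\item show that this gate is a tangency of codimension one, near which the
nonwandering set is under control.
\end{itemize}

The function $T$ is lower semicontinuous, so the set $\cC$ of its continuity points
is residual. Thus $\cC\setminus\cG$ is dense in $\cU$. For $\xi\in\cU\cap\cC$ we have
$T<1$. Indeed, the set $\{T=2\}$ is open and contained in $\cG$, and an arc with
$T=1$ is the limit of the arcs $(f_{(1-\varepsilon)t})$, which have $T=2$. We also
have $f_T\notin\cO$, since otherwise all nearby arcs would lie in $\cG$. Therefore
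\begin{equation}\label{eq:OMS}
 \xi\in\cU\cap\cC,\quad f_t\in\cO\text{ for all }t\leq s
 \quad\Longrightarrow\quad T(\xi)>s.
\end{equation}

Theorem~\ref{thm:closing} applies to any arc in $\cU\cap\cC\setminus\cG$. Conjugation
by $\Theta_t$ is a homeomorphism of the space of arcs which preserves $T$ and $\cG$.
Replacing $\cU$ by its image, we may assume that $\cU$ contains an arc with a gate.

\subsection{Periodic gates}

\begin{lemma}\label{lem:exit}
Let $\xi\in\cU$ have a gate at $(s,z)$. Then $\xi$ is a limit of arcs which have a
hyperbolic periodic point in $B$ at time $s$. It is also a limit of arcs
$\xi_n\in\cU\setminus\cG$ with $T(\xi_n)\to s$.
\end{lemma}
\textbf{Proof:} If $z$ is not periodic, then all periodic orbits of $f_s$ are
hyperbolic by G2, and Q2 applies. So in any case $z$ is a hyperbolic periodic point
of some $g$ close to $f_s$. The arc $(g\circ f_s^{-1}\circ f_t)$ proves the first
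statement.

The property obtained is open, so we can choose $\xi_n\to\xi$ in $\cC\setminus\cG$
which have it. Fix $\delta'\in(0,\delta)$. By G1 and \eqref{eq:OMS},
$T(\xi_n)>s-\delta'$ for large $n$. For large $n$ the arc $\xi_n$ has no chain
recurrent point in $\bar B$ at time $s-\delta'$, and none on $\partial B$ during
$[s-\delta',s]$. So the periodic point in $B$ cannot be continued over this interval.
Hence $T(\xi_n)\leq s$. \qed

\begin{lemma}\label{lem:nonper}
If $\xi\in\cU$ has a gate at $(s,z)$, then $z$ is not periodic for $f_s$.
\end{lemma}
\textbf{Proof:} Suppose that $z$ has period $k$. Since $z$ is isolated in $K$, the
class $K$ is the orbit of $z$. By G3 the function $H\circ f_s^k-H$ has a maximum at
$z$, so $dH(z)\circ Df_s^k(z)=dH(z)$. We apply Lemma~\ref{lem:down} to a map
\begin{equation}\label{eq:lateral}
 \varphi(x',x_d)=(x'+\lambda(x)Px',\,x_d),
\end{equation}
where $\lambda$ is a cut-off function and $P$ is a small matrix. In this way we can
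assume that $Df_s^k(z)$ is hyperbolic on $\ker dH(z)$.

Every loop of a diffeomorphism $g$ close to $f_s$ is then either a hyperbolic
periodic orbit or close to $K$. In the second case its part near $z$ lies in a
one-dimensional center manifold, on which $g^k$ is increasing. So it consists of
periodic points. Hence $\Omega(g)=\mathrm{Per}(g)$, contrary to the second statement
of Lemma~\ref{lem:exit}. \qed

\subsection{Gates with the least number of periodic orbits}

Consider any gate of an arc in $\cU$, and let $\Gamma$ be the orbit of $z$. The point
$z$ is non-periodic and isolated in $K$, so it lies in no $\alpha$- or $\omega$-limit
set of a point of $K$. By G2 these limit sets are hyperbolic periodic orbits. They
persist for $t<s$, so there are finitely many of them. We call the number of periodic
orbits in $K$ the \emph{complexity} of the gate.

Thus $K$ consists of finitely many periodic orbits and of connections between them,
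and the directed graph of these connections is strongly connected. Every cycle of
connections is a loop, so it contains $\Gamma$. Let $q=\alpha(z)$ and $p=\omega(z)$.
A simple path in the graph which starts at $p$ does not use $\Gamma$. This has two
consequences. First, $p$ is joined to $q$ by connections in $K\setminus\Gamma$, or
$p=q$. Second,
\begin{equation}\label{eq:only}
 K\cap W^s(p)=p\cup\Gamma,\qquad K\cap W^u(q)=q\cup\Gamma,
\end{equation}
because another connection ending at $p$, or by symmetry starting at $q$, would lie
on a cycle which avoids $\Gamma$.

Lemma~\ref{lem:move} does not increase the complexity. Indeed, the classes $K_n$ of
the points $b_n$ accumulate inside $K$. Their periodic orbits avoid $\bar B$ by
Lemma~\ref{lem:nonper}, and so by \eqref{eq:outside} they are continuations of
periodic orbits in $K$.

\begin{definition}
A gate of an arc in $\cU$ is \emph{regular} if its complexity is minimal among all
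such gates, and all connections in $K\setminus\Gamma$ are transversal.
\end{definition}

\begin{lemma}\label{lem:regular}
Some arc in $\cU$ has a regular gate.
\end{lemma}
\textbf{Proof:} Let $\xi$ have a gate of minimal complexity. By
Lemma~\ref{lem:down} there is $\varphi$ supported in $B$ such that
$(\varphi\circ f_t)\in\cU$ and $\varphi\circ f_t\in\cO$ for $t\leq s$. By
Lemma~\ref{lem:exit} we can choose $\xi_n=(f_{n,t})\to\xi$ with a hyperbolic periodic
point in $B$ at time $s$, and with $(\varphi\circ f_{n,t})\in\cC$. By \eqref{eq:OMS},
$\varphi\circ f_{n,t}\in\MS$ for $t\leq s$. So for these $t$ all connections of
$f_{n,t}$ which avoid $\bar B$ are transversal.

The periodic orbit gives a return with $H(a)\geq H(b)$. Apply Lemma~\ref{lem:move}
with $\alpha_n=\beta_n=0$. The new gate has minimal complexity. The connections in
its class, other than the orbit of $b_n$, avoid $\bar B$, and so they are
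transversal. \qed

From now on the gate is regular. Choose small compact discs $D^s\subset W^s(p)$ and
$D^u\subset W^u(q)$ in $B$, centered at $z$, such that the forward iterates of $D^s$
and the backward iterates of $D^u$ avoid $\bar B$. They have continuations $D^s(g)$
and $D^u(g)$ for $g$ close to $f_s$, which we take to be graphs over fixed domains.
Along an arc these graphs are jointly $C^1$ in $t$ and in the point, and they depend
continuously on the arc. The transversal connections from $p$ to $q$ persist and
avoid $\bar B$. Hence
\begin{equation}\label{eq:product}
 \text{every pair in }D^s(g)\times D^u(g)\text{ is a return of }g.
\end{equation}

By G3, $H>0$ on $D^s\setminus\{z\}$ and $H<0$ on $D^u\setminus\{z\}$. So both discs
are tangent to $\ker dH(z)$ at $z$. Let $w$ be the velocity at $t=s$ of the center of
$D^u(f_t)$ minus the velocity of the center of $D^s(f_t)$. From G3 and
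\eqref{eq:product} for $t<s$ we get
\begin{equation}\label{eq:speed}
 dH(z)w\geq0.
\end{equation}

The next lemma says that the returns \eqref{eq:product} are the highest ones, and
that this is a robust property.

\begin{lemma}\label{lem:top}
Let the gate be regular. Let $g$ be sufficiently close to $f_s$, and let
$\alpha,\beta$ be sufficiently $C^1$ small functions on $\bar B$. If
\[
 G(b,a)=H(a)-H(b)+\alpha(a)+\beta(b)
\]
is nonpositive on $D^s(g)\times D^u(g)$, then it is negative on all other returns of
$g$.
\end{lemma}
\textbf{Proof:} Otherwise we have $g_n\to f_s$ and $\alpha_n,\beta_n\to0$, with
$G_n\leq0$ on $D^s(g_n)\times D^u(g_n)$ and $G_n\geq0$ at some other return. Adding a
small bump to $\alpha_n$ or $\beta_n$, away from the corresponding disc, we make the
last inequality strict. Put $f_{n,t}=g_n\circ f_s^{-1}\circ f_t$.

The returns $(t,b,a)$ of this arc with $t\in[s-\delta,s]$ and $G_n(b,a)\geq0$ tend to
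$(s,z,z)$ uniformly. Suppose that such a return has
$(b,a)\in D^s(f_{n,t})\times D^u(f_{n,t})$. Move $b$ and $a$ with the discs from time
$t$ to time $s$. During this motion $G_n$ has derivative $dH(z)w+o(1)$, and at the
end it is nonpositive. By \eqref{eq:speed} there are $\varepsilon_n\to0$ such that
$G_n(b,a)\leq\varepsilon_n(s-t)$ for all such returns.

The maximum of $G_n(b,a)-\varepsilon_n(s-t)$ over all returns with
$t\in[s-\delta,s]$ is positive. So it is attained at a return $(t_n,b_n,a_n)$ with
\begin{equation}\label{eq:notin}
 (b_n,a_n)\notin D^s(f_{n,t_n})\times D^u(f_{n,t_n}).
\end{equation}
Lemma~\ref{lem:move} gives an arc in $\cU$ with a gate at $(t_n,b_n)$. By minimality
its class $K_n$ contains the continuations of all periodic orbits of $K$, in
particular of $p$ and $q$.

Being a nontrivial loop, $K_n$ contains a point $y_n$ in a fundamental domain of the
local stable manifold of the continuation of $p$. By \eqref{eq:only} a subsequence of
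$y_n$ tends to $f_s^k(z)$ for some $k>0$. The $k$-th preimage of $y_n$ lies in
$K_n\cap B=\{b_n\}$. Its forward orbit follows that of $z$ and avoids $B$, so
$b_n\in D^s(f_{n,t_n})$. In the same way, $K_n$ contains a point of the local
unstable manifold of the continuation of $q$, whose orbit enters $B$ after a bounded
time, necessarily at $b_n=\varphi_{n,t_n}(a_n)$. So $a_n\in D^u(f_{n,t_n})$. This
contradicts \eqref{eq:notin}. \qed

\subsection{The tangency has codimension one}

\begin{lemma}\label{lem:codim}
For a regular gate, $\dim D^s+\dim D^u\geq d-1$.
\end{lemma}
\textbf{Proof:} Suppose not. Then $p\neq q$, and the annihilator $\cN$ of
$T_zD^s+T_zD^u$ has dimension at least two. The idea is to rotate the height inside
$\cN$ until Lemma~\ref{lem:top} fails.

For a return $\sigma=(t,b,a)$ of $\xi$ with $t\leq s$ put
\[
 |\sigma|=|a|+|b|+(s-t),\qquad
 r(\sigma)=\dist(a,D^u(f_t))+\dist(b,D^s(f_t)).
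\]
Let $\cZ$ be the set of those $\zeta\in\cN$ for which $\zeta(a-b)\leq o(|\sigma|)$ as
$|\sigma|\to0$. It is a closed cone containing $\zeta_0=dH(z)$. We claim that if
$\zeta\in\cZ$ is not a nonpositive multiple of $\zeta_0$, then for some $c>0$
\begin{equation}\label{eq:sharp}
 \zeta(a-b)\leq-c\,r(\sigma)+o(|\sigma|).
\end{equation}

Choose a vector $v$ with $\zeta(v)=1$ and $\zeta_0(v)>0$. Since $\zeta\in\cZ$, there
is a $C^1$ function $\omega$ with $\omega(0)=\omega'(0)=0$, positive on $(0,\infty)$,
such that
\[
 \zeta(a-b)<\omega(|a|)+\omega(|b|)+\omega(s-t)
\]
for small $|\sigma|\neq0$. Near $(s,0)$ put
\[
 \varphi_t(x)=x-\bigl(4\omega(|x|)+2\omega(|s-t|)\bigr)v,\qquad
 H_1(x)=\zeta(x)+\omega(|x|).
\]
Cut off $\varphi_t$ in a neighborhood of $(s,0)$ so small that the resulting arc is
$C^1$ close to the identity. By Lemma~\ref{lem:down} the arc $(\varphi_t\circ f_t)$
has a regular gate at $(s,z)$. Near $0$ we have $dH_1v\geq1/2$, so for small
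$|\sigma|\neq0$
\[
 H_1(\varphi_t(a))\leq\zeta(a)-\omega(|a|)-\omega(s-t)<H_1(b).
\]
For $t\leq s$ close to $s$, chains between points close to $z$ meet $\bar B$ only
close to $z$, because $z\dashv y\dashv z$ with $y\in\bar B$ forces $y=z$. Hence, by
Lemma~\ref{lem:descent}, $H_1$ is also a height for this gate.

Apply Lemma~\ref{lem:top} to the height $H_1$, in a smaller ball, and to
$g=\varphi_t\circ f_t$. As $\alpha$ and $\beta$ take bumps at $\varphi_t(a)$ and at
$b$ which vanish on $D^u(g)$ and on $D^s(g)$, respectively. Their values at these
points can be taken to be a fixed small multiple of the distances to the discs. The
hypothesis of the lemma holds by \eqref{eq:product} and G3. Since $\varphi_t$ and
$H_1$ differ from the identity and from $\zeta$ by $o(|\sigma|)$, we get
\eqref{eq:sharp}.

By the $\lambda$-lemma, $W^u(p)$ contains discs which converge to $D^u$ in $C^1$ and
whose backward orbits avoid $B$. They cut a disc through $z$, complementary to $D^u$,
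at points $a_n\to z$. We have $a_n\neq z$ because $p\neq q$. The triples $(s,z,a_n)$
are returns, and we may assume that $a_n/|a_n|\to e\notin T_zD^u$. So
\eqref{eq:sharp} implies
\begin{equation}\label{eq:e}
 \zeta(e)<0
\end{equation}
for every $\zeta$ as in the claim.

Since $\dim\cN\geq2$, there is a nonzero $\zeta_1\in\cN$ with $\zeta_1(e)=0$ and
$\zeta_1(w)\geq0$. By \eqref{eq:e} it is not a multiple of $\zeta_0$. For
$a\in D^u(f_t)$ and $b\in D^s(f_t)$ we have
$\zeta_1(a-b)=(t-s)\zeta_1(w)+o(|\sigma|)$. Hence for all returns
\[
 \zeta_1(a-b)\leq C\,r(\sigma)+o(|\sigma|).
\]
Together with \eqref{eq:sharp} this shows that if a point $\zeta$ of the segment
$[\zeta_0,\zeta_1]$ lies in $\cZ$, then so does $\zeta+\varepsilon\zeta_1$ for all
small $\varepsilon>0$. As $\cZ$ is a closed cone, it contains the whole segment. Then
$\zeta_1$ contradicts \eqref{eq:e}. \qed

\subsection{The nonwandering set near a regular gate}

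\begin{lemma}\label{lem:G}
The set $\cG$ is residual.
\end{lemma}
\textbf{Proof:} Take an arc $\xi\in\cU$ with a regular gate. By
Lemma~\ref{lem:codim}, after a perturbation \eqref{eq:lateral} we may assume that
$T_zD^s+T_zD^u=\ker dH(z)$. The projections of the two discs to $\{x_d=0\}$ are then
transversal. So for $g$ close to $f_s$ there are $C^1$ coordinates $(y,y_u,y_s,x_d)$
on a small box around $z$, depending continuously on $g$, in which
\[
 D^u(g)=\{y_s=0,\ x_d=F^u(y,y_u)\},\qquad D^s(g)=\{y_u=0,\ x_d=F^s(y,y_s)\}.
\]
Put $\mu(g)=\max_y\bigl(F^u(y,0)-F^s(y,0)\bigr)$. If $\mu(g)=0$, then the maximum is
attained in the interior, and $g$ has a tangency orbit. By G3 and
\eqref{eq:product}, $\mu(f_t)<0$ for $t<s$ close to $s$.

Let $\xi_n\notin\cG$ be the arcs from Lemma~\ref{lem:exit}, and let $g_n$ be the
diffeomorphism at the first bifurcation of $\xi_n$. Then $g_n\to f_s$. For large $n$
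the function $\mu$ is negative on $\xi_n$ at a fixed time before $s$, and it cannot
vanish before the first bifurcation. Hence $\mu(g_n)\leq0$.

For $g_n$ define
\[
 \chi_n=F^u(y,y_u)+F^s(y,y_s)-F^s(y,0).
\]
The function $x_d-\chi_n$ vanishes on $D^u(g_n)$, and it is at least
$-\mu(g_n)\geq0$ on $D^s(g_n)$. The limit of $\chi_n$ vanishes at $z$ together with
its derivative. So there are cut-off functions $\lambda_n$ with values in $[0,1]$,
equal to $1$ on balls which shrink slowly to $z$, such that $H_n=H-\lambda_n\chi_n$
tends to $H$ in $C^1$. If the balls shrink slowly enough, then outside them $H<0$ on
$D^u(g_n)$ and $H>0$ on $D^s(g_n)$. Therefore
\[
 H_n\leq0\ \text{ on }D^u(g_n),\qquad H_n\geq0\ \text{ on }D^s(g_n).
\]

Fix a large $n$. By Lemma~\ref{lem:top}, $H_n(a)<H_n(b)$ for every return of $g_n$,
except when $b\in D^s(g_n)$, $a\in D^u(g_n)$ and $H_n(a)=H_n(b)=0$. By
Lemma~\ref{lem:descent}, every chain recurrent point of $g_n$ in $\bar B$ belongs to
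$D^s(g_n)\cap D^u(g_n)$. At such a point both discs are tangent to $\ker dH_n$, so it
lies on a tangency orbit.

Since $\xi_n\notin\cG$, there is a non-periodic point $x\in\Omega(g_n)$ whose orbit
is not a tangency orbit, and hence avoids $\bar B$. A small neighborhood $W$ of a
finite piece of this orbit is disjoint from $\bar B$, from the finitely many periodic
orbits of $g_n$, from the forward iterates of $D^s(g_n)$ and from the backward
iterates of $D^u(g_n)$. By Q1 there is $g$ close to $g_n$, equal to $g_n$ outside
such a set $W$, with a periodic point in $W$. The discs of $g$ are those of $g_n$.

By \eqref{eq:outside} the new periodic orbit meets $B$. Its successive visits to $B$
form returns, and one of them has $H_n(a)\geq H_n(b)$. A periodic point in $B$ cannot
lie on $D^s(g)$, so this contradicts Lemma~\ref{lem:top}. Thus the set $\cU$ does not
exist. \qed

\noindent\textbf{Proof of Theorem~\ref{thm:main}:} Take $\xi\in\cG$ as in
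Lemma~\ref{lem:one}, with $T\leq1$. Such arcs, together with those for which $T=2$,
form a residual set by Lemma~\ref{lem:G}. The hyperbolic periodic orbits of $f_T$
persist for $t<T$, where the number of periodic orbits is finite and constant. There
is at most one degenerate orbit. Hence $f_T$ has finitely many periodic orbits, and
the only other orbit which can be nonwandering is the degenerate one. If there were
no degenerate orbit, then $f_T$ would be Morse--Smale. \qed

\section{Notes on the regularity}

The perturbations in Theorem~\ref{thm:closing} are small in the phase variable and in
the parameter, but only in the $C^1$ sense. The same is true of Q1, Q2 and of the
bumps in Section~\ref{sec:main}. So the proof gives no information about generic
$C^r$ arcs with $r\geq2$. For smooth arcs the conjecture is usually stated together
with the conditions on higher derivatives which make the degenerate orbit an
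elementary bifurcation or a quadratic tangency. These conditions have no meaning for
$C^1$ arcs, and this is why they are absent from Theorem~\ref{thm:main}.

\end{document}
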